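\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{clly}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Hy}{{\mathbb{H}}}
\newcommand{\A}{{\mathcal{A}}}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\begin{document}
\title{Actions of lattices with rank one factors on tori: Lifts and semiconjugacies.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brown, Rodriguez Hertz and Wang proved that a continuous action of a higher rank lattice on a torus is virtually semiconjugate to its linear part, provided that the linear part has a hyperbolic element, the action lifts to the universal covering, and the ambient group has no factor of rank one.
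We show that the last hypothesis cannot be removed: the theorem fails for $\SL(2,\Z[\sqrt2])$ on $\T^{12}$.
The lifting hypothesis, on the other hand, is virtually automatic for every irreducible lattice of higher rank, even when the semiconjugacy does not exist. We also give a condition on the linear part that forces a semiconjugacy, and prove that it is sharp for products of copies of $\SL(2,\R)$.
\end{abstract}
\maketitle

\section{Introduction.}
Let $\alpha$ be an action of a group $\Gamma$ by homeomorphisms of the torus $\T^d=\R^d/\Z^d$. The induced action on $H_1(\T^d,\Z)$ is a homomorphism $\rho:\Gamma\to\GL(d,\Z)$, called the {\em linear part} of $\alpha$. It is itself an action on $\T^d$, and we want to know whether it is a factor of $\alpha$.

\begin{defi}
The action $\alpha$ lifts if it is covered by an action of $\Gamma$ on $\R^d$. It is semiconjugate to an action $\beta$ if there is a continuous map $h:\T^d\to\T^d$, homotopic to the identity, such that $h\alpha(\gamma)=\beta(\gamma)h$ for all $\gamma$. A property holds virtually if it holds for the restriction to a subgroup of finite index.
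\end{defi}

For a single map with hyperbolic linear part the semiconjugacy always exists, by a theorem of Franks \cite{fr}. In a larger group each hyperbolic element has its own semiconjugacy, and the problem is whether one map serves for all the elements.

Throughout the article $G=G_1\times\cdots\times G_l$ has real rank at least two. Each {\em factor} $G_i$ is noncompact, and is the group of real points of a simply connected, almost simple real algebraic group. The group $\Gamma$ is an irreducible lattice in $G$. Examples are $\SL(3,\Z)$ in $\SL(3,\R)$ and $\SL(2,\Z[\sqrt2])$ in $\SL(2,\R)\times\SL(2,\R)$.

Margulis and Qian \cite{mq} and Fisher and Whyte \cite{fw} constructed semiconjugacies for lattice actions preserving a measure of full support. The result closest to ours needs no measure. It is due to Brown, Rodriguez Hertz and Wang \cite{brw}, who proved it for nilmanifolds: {\em if every factor has rank at least two, $\alpha$ lifts, and some $\rho(\gamma)$ is hyperbolic, then $\alpha$ is virtually semiconjugate to $\rho$.} They verified the lifting hypothesis in several cases, among them $\SL(n,\Z)$ acting on $\T^n$ with $n\geq5$. Factors of rank one were allowed by H. Lee \cite{lee}, for smooth volume preserving actions under an irreducibility assumption.

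For continuous actions this leaves three questions:
\begin{enumerate}
\item Does the theorem of \cite{brw} hold for all irreducible lattices of higher rank?
\item For such a lattice, does an action with hyperbolic linear part always lift, at least virtually?
\item Which linear parts force a semiconjugacy?
\end{enumerate}

We answer (1) negatively and (2) affirmatively. To discuss (3), recall that by superrigidity \cite{ma}, \cite[Corollary 16.1.4]{mo} there is a finite index subgroup $\Gamma'$ on which
$$
\rho(\gamma)=\tau(\gamma)\kappa(\gamma).
$$
Here $\tau:G\to\GL(d,\R)$ is a continuous representation, and $\kappa$ takes values in a compact group $K$ that centralizes $\tau(G)$. We fix such a decomposition.

\begin{defi}
The constituents of $\rho$ are the irreducible subrepresentations of $\tau$ in $\C^d$. The support of an irreducible representation of $G$ is the set of factors acting nontrivially on it. The representation is thin if its support is a single factor, and this factor has real rank one.
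\end{defi}

If some $\rho(\gamma)$ is hyperbolic, then no constituent is trivial. The converse fails, for instance for the adjoint representation of $\SL(3,\Z)$. Our results are the following.\\
If no constituent is trivial or thin, then $\alpha$ is virtually semiconjugate to $\rho$ (Theorem \ref{semi}).\\
If no constituent is trivial, then $\alpha$ virtually lifts (Theorem \ref{lift}).\\
If a constituent is supported on a single factor $\SL(2,\R)$, then a multiple of $\rho$ is the linear part of an action that is not virtually semiconjugate to any affine action (Theorem \ref{counter}). This happens for $\SL(2,\Z[\sqrt2])$ on $\T^{12}$, with a hyperbolic element (Corollary \ref{hilbert}).\\
For products of copies of $\SL(2,\R)$, these statements combine into a characterization (Corollary \ref{iff}).

The positive results come from a statement on cocycles with values in $E\otimes V$, where $V$ is a finite dimensional representation and $E$ is an arbitrary Banach space with an isometric action. Hilbert spaces $E$ were studied by Fisher and Hitchman \cite{fh}. As in \cite{brw}, we pass from $\Gamma$ to $G$ using the estimate of \cite{lmr}, solve the equation along a split torus by a contraction, and then use commutation with root subgroups. The reduction of a cocycle to a quotient of $G$ is in the spirit of Shalom \cite{sh} and of Bader, Furman, Gelander and Monod \cite{bfgm}. The counterexample starts with the blow-up of a fixed point, a device of Katok and Lewis \cite{kl}.

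\section{Sufficient conditions for the existence of lifts and semiconjugacies.}

We use the following known facts, which apply equally to the finite index subgroups of $\Gamma$. Let $\ell(g)$ be the distance from $g$ to $1$ in a left invariant Riemannian metric on $G$.
\begin{enumerate}
\item[(F1)] The group $\Gamma$ is finitely generated, and $H^1(\Gamma,\R^d)=0$ for every linear action of $\Gamma$ on $\R^d$ \cite[Chapter IX]{ma}.
\item[(F2)] The word length of $\gamma\in\Gamma$ is at most $C(\ell(\gamma)+1)$ \cite{lmr}. For some $\epsilon>0$, the function $x\Gamma\mapsto\exp(\epsilon\min_\gamma\ell(x\gamma))$ is integrable on $G/\Gamma$ \cite{km}.
\item[(F3)] Each factor $G_i$ acts ergodically on $G/\Gamma$, and the image of $\Gamma$ in $G/G_i$ is dense (see \cite{mo}).
\item[(F4)] A connected semisimple Lie group with finite center has zero continuous cohomology, in every degree, with coefficients in a nontrivial irreducible finite dimensional representation \cite{bw}.
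\end{enumerate}

Let $E$ be a Banach space on which $\Gamma$ acts by linear isometries, and let $Q=G/G_j$. Denote by $E_Q$ the set of $e\in E$ such that $\gamma e\to e$ when the image of $\gamma$ in $Q$ tends to $1$. This is a closed invariant subspace. By (F3), the action on $E_Q$ extends to a continuous isometric action of $Q$.

\begin{prop}
\label{main}
Let $V$ be a nontrivial irreducible finite dimensional complex representation of $G$. Let $E$ be a separable complex Banach space on which $\Gamma$ acts by linear isometries, and let $c:\Gamma\to E\otimes V$ be a cocycle.
\begin{enumerate}
\item[(a)] If $V$ is not thin, then $c$ is a coboundary.
\item[(b)] If $G_j$ is not in the support of $V$ and $Q=G/G_j$, then $c$ is cohomologous to the restriction of a continuous cocycle $Q\to E_Q\otimes V$.
\end{enumerate}
\end{prop}

The proof takes the next two subsections. We write $g_V$ for the operator of $g$ on $V$, and we put a norm on $E\otimes V$ by choosing a basis of $V$.

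\subsection{The induction argument.}
The cocycle defines an affine action $\gamma*w=\gamma w+c(\gamma)$ on $E\otimes V$. It is a coboundary exactly when this action has a fixed point.

For $0<p\leq1$, let $F$ be the space of measurable maps $\varphi:G\to E$, modulo null sets, such that
$$
\varphi(x\gamma)=\gamma^{-1}\varphi(x)\qquad\mbox{and}\qquad\|\varphi\|=\int_{G/\Gamma}|\varphi|^p<\infty .
$$
The distance $\|\varphi-\varphi'\|$ is complete, and $\|t\varphi\|=|t|^p\|\varphi\|$. The group $G$ acts continuously by the isometries $(g_F\varphi)(x)=\varphi(g^{-1}x)$.

If $\varphi$ is fixed by a factor $G_i$, then $|\varphi|$ is constant by (F3). So the subspace $F^{G_i}$ of fixed vectors is a Banach space for the essential supremum norm, and this norm gives its topology.

Consider now the measurable maps $\psi:G\to E\otimes V$ satisfying
\begin{equation}
\label{equi}
\psi(x\gamma)=\gamma^{-1}*\psi(x).
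\end{equation}
The group $G$ acts on them by $(g\psi)(x)=\psi(g^{-1}x)$. We identify the difference of two such maps with
$$
x\mapsto x_V\big(\psi(x)-\psi'(x)\big),
$$
whose coordinates satisfy the equivariance condition defining $F$. Under this identification $g$ acts on differences as $g_F\otimes g_V$.

\begin{lemma}
\label{integrable}
If $p$ is small, there is a map $\psi_0$ satisfying \eqref{equi} such that $g\mapsto g\psi_0-\psi_0$ is a continuous map from $G$ to $F\otimes V$.
\end{lemma}
\begin{proof}
Choose a Borel fundamental domain $\mathcal F$ with $\ell(x)\leq\ell(x\gamma)+1$ for all $x\in\mathcal F$ and $\gamma\in\Gamma$. Put $\psi_0(x\gamma)=\gamma^{-1}*0$ for $x\in\mathcal F$.

If $x,x'\in\mathcal F$ and $g^{-1}x=x'\gamma$, then $\ell(\gamma)\leq2\ell(x)+2\ell(g)+1$. The norm of $\gamma^{-1}*0$ grows at most exponentially with the word length of $\gamma$, and that of $x_V$ at most exponentially with $\ell(x)$. By the first part of (F2),
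$$
\big|x_V\big(\psi_0(g^{-1}x)-\psi_0(x)\big)\big|\leq C\exp\big(C\ell(x)+C\ell(g)\big)\qquad(x\in\mathcal F).
$$
By the second part, the $p$-th power of this bound is integrable on $\mathcal F$ when $Cp\leq\epsilon$. Translation is continuous for local convergence in measure, so dominated convergence gives continuity in $g$.
\end{proof}

Fix such a $p$ and let $\A=\psi_0+F\otimes V$. This is an affine space on which $G$ acts. Each base point $\psi\in\A$ gives a continuous cocycle $b(g)=g\psi-\psi$. A point of $\A$ fixed by $G$ is almost everywhere constant, and by \eqref{equi} its value is a fixed point of the action $*$.

\subsection{The commutation argument.}
Let $A=A_1\times\cdots\times A_l$ be the identity component of a maximal split torus of $G$. Write $V=\bigoplus V_\chi$, where the weights $\chi$ are homomorphisms from $A$ to the positive reals. Let $V_0$ be the subspace fixed by $A$; it may be zero. The root space of a root $\xi$ is denoted $\mathfrak g_\xi$. The root spaces of $G_i$ generate its Lie algebra.

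We will repeatedly use the following observation: if an element or a subgroup has a unique fixed point, then its centralizer fixes that point.

\begin{lemma}
\label{mautner}
Let $F'$ be $F$ or one of the quotients $F/F^{G_j}$.
\begin{enumerate}
\item If $1\neq a\in A_i$, then $(F')^a=(F')^{G_i}$ and $(F'\otimes V)^a\subset(F')^{G_i}\otimes V$.
\item If $G_i$ is in the support of $V$, then $(F'\otimes V)^{G_i}=0$.
\item The quotient $F/F^{G_i}$ has no nonzero vector fixed by $G_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The equality in (1) is Mautner's lemma. Suppose that $a\varphi=\varphi$ and $a^nua^{-n}\to1$ as $n\to+\infty$ or as $n\to-\infty$. Then $\|u\varphi-\varphi\|=\|a^nua^{-n}\varphi-\varphi\|\to0$. Such elements $u$ generate $G_i$. For the inclusion, note that $a$ acts on $F'\otimes V_\chi$ as $\chi(a)$ times an isometry. Hence a fixed vector has components only where $\chi(a)=1$, and their coordinates are fixed by $a$.

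By (1), a vector fixed by $G_i$ lies in $(F')^{G_i}\otimes V^{G_i}$. The subspace $V^{G_i}$ is $G$-invariant and proper, so it is zero. This gives (2).

If $g\varphi-\varphi\in F^{G_i}$ for all $g\in G_i$, then $g\mapsto g\varphi-\varphi$ is a homomorphism from a perfect group to an abelian group. It is therefore zero, which proves (3).
\end{proof}

\begin{lemma}
\label{white}
Suppose that $G_i$ is in the support of $V$ and that $b(G_i)\subset F^{G_i}\otimes V$ for some base point. Then $G$ has a fixed point in $\A$.
\end{lemma}
\begin{proof}
Since $V^{G_i}=0$, there are $g_1,\ldots,g_r\in G_i$ and linear maps $T_k:V\to V$ such that $\sum_kT_k((g_k)_V-1)=\id$. Put $w=\sum_k(1\otimes T_k)b(g_k)$.

Let $\mu$ be a continuous functional on the Banach space $F^{G_i}$. By (F4), there is $v\in V$ with $(\mu\otimes1)b(g)=gv-v$ for all $g\in G_i$. The choice of the $T_k$ gives $v=(\mu\otimes1)w$. By the Hahn--Banach theorem, $b(g)=gw-w$ on $G_i$. So $G_i$ has a fixed point. It is unique by Lemma \ref{mautner}(2), and hence fixed by $G$.
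\end{proof}

The next lemma solves the equation along $A$ for the nontrivial weights, and gives information on the remaining part.

\begin{lemma}
\label{zero}
There is a base point for which $b(A)\subset F\otimes V_0$. For this base point, if $X\in\mathfrak g_\xi$, $\mu\in V^*$, $a\in A$ and $\xi(a)=1$, then
$$
(1\otimes\mu X)\,b(a)\in(a_F-1)F .
$$
If $G_i$ is in the support of $V$, the functionals $\mu X$, with $X$ in a root space of $G_i$, span $V_0^*$.
\end{lemma}
\begin{proof}
Choose $a_0\in A$ with $\chi(a_0)\neq1$ for all nontrivial weights. On each $F\otimes V_\chi$ with $\chi$ nontrivial, either $a_0$ or its inverse is a contraction. So $a_0$ has a unique fixed point in $\A/(F\otimes V_0)$, and $A$ fixes it. Any point of $\A$ above it is a suitable base point.

Let $u=\exp X$. It commutes with $a$, so the cocycle identity gives
$$
(a-1)b(u)=(u-1)b(a).
$$
Take the components in $F\otimes V_\xi$, where $a$ acts as $a_F\otimes1$. Since $b(a)\in F\otimes V_0$, we obtain
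$$
\big((a_F-1)\otimes1\big)b(u)_\xi=(u_F\otimes X)\,b(a).
$$
Now apply $u_F^{-1}\otimes\mu$, and use that $u_F$ commutes with $a_F$. This proves the second assertion.

Finally, a vector annihilated by all the root spaces of $G_i$ belongs to $V^{G_i}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $G_i$ be in the support of $V$. We start from the base point of Lemma \ref{zero}.

{\bf Step 1.} {\em If $G_i$ has rank at least two, then $G$ has a fixed point in $\A$.}

Let $F'=F/F^{G_i}$. By Lemma \ref{mautner}, an element $1\neq a\in A_i$ fixes no nonzero vector of $F'$ or of $F'\otimes V$. Take a basis of $V_0^*$ formed by functionals $\lambda=\mu X$, with $X\in\mathfrak g_\xi$ and $\xi$ a root of $G_i$. For each of them, the cocycle $(1\otimes\lambda)b$ defines an affine action of $A$ on $F'$.

The rank assumption provides $1\neq a\in A_i$ with $\xi(a)=1$. By Lemma \ref{zero}, $a$ has a fixed point for this action. It is unique, so $A$ fixes it. Doing this for every $\lambda$ in the basis, we obtain a point $w\in\A/(F^{G_i}\otimes V)$ fixed by $A$.

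For each root $\xi$ of $G_i$, choose again $1\neq a\in A_i$ with $\xi(a)=1$. Then $w$ is the unique fixed point of $a$, so $\exp\mathfrak g_\xi$ fixes $w$. Hence $G_i$ fixes $w$, and Lemma \ref{white} applies.

{\bf Step 2.} {\em If $j\neq i$, there is a base point with $b(G)\subset F^{G_j}\otimes V$.}

Take $1\neq a\in A_j$. All the roots of $G_i$ are trivial on $a$, so Lemma \ref{zero} gives $b(a)\in(a-1)(F\otimes V_0)$. Thus $a$ has a fixed point in $\A$. Its image $w$ in $\A/(F^{G_j}\otimes V)$ is the unique fixed point of $a$ there, by Lemma \ref{mautner}(1) and (3). So $G_i$ fixes $w$. By Lemma \ref{mautner}(2), $w$ is the unique fixed point of $G_i$, and so $G$ fixes it.

{\bf Step 3.} {\em Proof of (a).}

If $V$ is not thin, its support contains a factor of rank at least two, or two different factors $G_i$ and $G_j$. In the first case use Step 1. In the second, use Step 2 and then Lemma \ref{white} for $G_j$. In both cases $G$ has a fixed point in $\A$, so $c$ is a coboundary.

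{\bf Step 4.} {\em Proof of (b).}

Take the base point $\psi$ of Step 2. Now $G_j$ acts trivially on $F^{G_j}\otimes V$. For $g\in G_i$ and $g'\in G_j$ this gives
$$
(g-1)b(g')=(g'-1)b(g)=0 .
$$
Hence $b(g')=0$ by Lemma \ref{mautner}(2), and $b$ is a continuous cocycle of $Q$.

The action of $G$ on $F^{G_j}$ is continuous for the essential supremum norm. Convolving with an approximate identity, we see that each element of $F^{G_j}$ has a continuous representative. Evaluation at $1$ is then an isometric $\Gamma$-equivariant map $F^{G_j}\to E_Q$. By density it is $Q$-equivariant. Therefore $B(g)=b(g)(1)$ is a continuous cocycle $Q\to E_Q\otimes V$.

For each $g$ and almost every $x$,
$$
\psi(g^{-1}x)-\psi(x)=x_V^{-1}\,b(g)(x),
$$
and the right side is continuous in $(g,x)$. By Fubini's theorem $\psi$ has a continuous representative, for which this identity and \eqref{equi} hold everywhere. Taking $x=1$, $g=\gamma$ and $w=\psi(1)$, we get $\gamma*w-w=B(\gamma)$. So $c$ is cohomologous to the restriction of $B$.
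\end{proof}

\subsection{Semiconjugacies.}
\label{setup}
Let $\alpha$ be an action on $\T^d$ with linear part $\rho$. Since our conclusions are virtual, we may assume that $\Gamma=\Gamma'$. Let
$$
\mathcal H=\{H:\R^d\to\R^d\mbox{ continuous}\ :\ H(x+k)=H(x)+k\mbox{ for all }k\in\Z^d\}.
$$
Choose a lift $\tilde\gamma$ of each $\alpha(\gamma)$, and put $\tilde\gamma\cdot H=\rho(\gamma)H\tilde\gamma^{-1}$. For a single map, this is the operator whose fixed point gives the semiconjugacy; see \cite{fr}, or \cite[Lemma 1]{iprx} for the circle.

The composition $\tilde\gamma\tilde\eta$ is the chosen lift of $\alpha(\gamma\eta)$ followed by the translation by some $e(\gamma,\eta)\in\Z^d$. The functions $u(\gamma)=\tilde\gamma\cdot\id-\id$ belong to $C(\T^d,\R^d)$, on which $\Gamma$ acts by $\gamma\varphi=\rho(\gamma)\varphi\,\alpha(\gamma)^{-1}$. They satisfy
\begin{equation}
\label{defect}
(\delta u)(\gamma,\eta):=u(\gamma)+\gamma u(\eta)-u(\gamma\eta)=-e(\gamma,\eta).
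\end{equation}
So the class $\bar u$ of $u$ modulo constants is a cocycle, whether or not $\alpha$ lifts.

Write $\C^d=\bigoplus_sW_s\otimes V_s$, where the $V_s$ are the constituents and $\Gamma$ acts unitarily on $W_s$ through $\kappa$. After complexification, $\bar u$ splits into cocycles
$$
c_s:\Gamma\to E_s\otimes V_s,\qquad E_s=C(\T^d,W_s)/W_s .
$$
The group $\Gamma$ acts isometrically on $E_s$ for the quotient of the supremum norm.

The following lemma is known \cite{hu}.

\begin{lemma}
\label{finite}
Every cocycle $t:\Gamma\to\T^d$ for the action $\rho$ is a coboundary on a subgroup of finite index.
\end{lemma}
\begin{proof}
Evaluating on generators, the cocycles form a closed subgroup of a torus. Its Lie algebra is the space of cocycles with values in $\R^d$. By (F1), its identity component consists of coboundaries. So $mt$ is a coboundary for some $m\geq1$, and $t$ is cohomologous to a cocycle with values in the finite group of $m$-torsion points. The set where that cocycle vanishes is a subgroup of finite index.
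\end{proof}

\begin{thm}
\label{semi}
If no constituent of $\rho$ is trivial or thin, then $\alpha$ is virtually semiconjugate to $\rho$.
\end{thm}
\begin{proof}
By Proposition \ref{main}(a) every $c_s$ is a coboundary. Taking real parts, so is $\bar u$. Hence there is $H\in\mathcal H$ such that $\tilde\gamma\cdot H-H$ is constant for every $\gamma$. The quotient map $h$ is homotopic to the identity and satisfies $h\alpha(\gamma)=\rho(\gamma)h+t(\gamma)$, where $t:\Gamma\to\T^d$ is a cocycle. On a subgroup of finite index $t(\gamma)=v-\rho(\gamma)v$, and there $h-v$ is a semiconjugacy.
\end{proof}

\subsection{Lifts.}
For a thin constituent the cocycle $c_s$ need not be a coboundary, as Section \ref{nec} will show. Still, it does not obstruct lifting.

\begin{thm}
\label{lift}
If no constituent of $\rho$ is trivial, then $\alpha$ virtually lifts. In particular, this holds if some $\rho(\gamma)$ is hyperbolic.
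\end{thm}
\begin{proof}
We claim that each $c_s$ is the image of a cocycle with values in $C(\T^d,W_s)\otimes V_s$. Coboundaries have this property. So by Proposition \ref{main} we may assume that $V_s$ is thin and that $c_s$ is the restriction of a continuous cocycle $B:Q\to(E_s)_Q\otimes V_s$, where $Q=G/G_j$. A factor $G_j$ outside the support exists because $G$ has rank at least two.

Drop the index $s$ and put $\tilde E=C(\T^d,W)$. For $\varphi\in\tilde E$, let $z(\varphi)$ be the center of the smallest closed ball of the Hilbert space $W$ containing $\varphi(\T^d)$. The map $\varphi\mapsto\varphi-z(\varphi)$ is continuous, commutes with $\Gamma$, and is unchanged when a constant is added to $\varphi$. It defines a continuous, equivariant, nonlinear section $\sigma:E\to\tilde E$. In particular $\sigma(E_Q)\subset\tilde E_Q$, and we have an exact sequence of representations of $Q$,
$$
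0\to W_Q\to\tilde E_Q\to E_Q\to0 .
$$
Since $Q$ has no compact factor, it acts trivially on the finite dimensional unitary representation $W_Q$.

Applying $\sigma$ to the coordinates of $B$ gives a continuous map $\tilde B:Q\to\tilde E_Q\otimes V$. Its coboundary is a continuous $2$-cocycle with values in $W_Q\otimes V$, which is a sum of copies of $V$. By (F4), we can subtract from $\tilde B$ a map with values in $W_Q\otimes V$ and obtain a cocycle. Its restriction to $\Gamma$ proves the claim.

Adding over $s$ and taking real parts, we find constants $t(\gamma)\in\R^d$ such that $u+t$ is a cocycle. By \eqref{defect}, $\delta t=e$. So $t$ is a cocycle modulo $\Z^d$. By Lemma \ref{finite}, on a subgroup of finite index $t(\gamma)=\rho(\gamma)v-v+k(\gamma)$ with $k(\gamma)\in\Z^d$. On this subgroup $e=\delta k$, which says that the lifts $\tilde\gamma-k(\gamma)$ form an action.
\end{proof}

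\section{Necessary conditions.}
\label{nec}

In this section $G_1=\SL(2,\R)$, and $\rho:\Gamma\to\GL(d,\Z)$ has a constituent whose support is $\{G_1\}$. This constituent is the complexification of $V=\Sym^m(\R^2)$ for some $m\geq1$. Let $U\subset\R^d$ be the sum of the $G$-submodules isomorphic to $V$, and let $U'$ be the sum of the other isotypic components. Both are invariant under $\Gamma'$. Put $n=\dim U$.

\begin{thm}
\label{counter}
There is an action of $\Gamma'$ by homeomorphisms of $\T^{(n+1)d}$, with a global fixed point and with linear part $\rho^{\oplus(n+1)}$, that is not virtually semiconjugate to any action by affine maps.
\end{thm}

We first find a pseudo-orbit in $U$ that is not at bounded distance from an orbit, and then insert it in an action on a torus.

\subsection{A pseudo-orbit that is not shadowed.}
Let $P\subset\GL(U)$ be the closed subgroup generated by the restrictions of $\tau(G_1)$ and $K$. Its elements have determinant $\pm1$. It contains the restriction to $U$ of each $\rho(\gamma)$, $\gamma\in\Gamma'$, which we denote again by $\gamma$.

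The rule $\tau(g)k\mapsto\pm g$ defines a homomorphism from $P$ onto $\mathrm{PSL}(2,\R)$ with compact kernel. So $P$ acts on the upper half plane $\Hy$, and the stabilizer of $i$ is compact. By (F3), every finite index subgroup of $\Gamma'$ has dense image in $\mathrm{PSL}(2,\R)$. In particular its image in $P$ is not discrete, and so $U'\neq0$.

Choose a Euclidean norm on $U$ invariant under the stabilizer of $i$. For $z\in\Hy$ put
$$
|v|_z=|xv|,\qquad\mbox{where }x\in P\mbox{ and }xz=i .
$$
The norms at two points at bounded hyperbolic distance are uniformly comparable.

\begin{lemma}
\label{pseudo}
There is a continuous map $f:P\to U$ with $f(1)=0$ such that:
\begin{enumerate}
\item for each $g\in P$, $f(gx)-gf(x)\to0$ as $x\to\infty$ in $P$;
\item for each $v\in U$ and each finite index subgroup $\Gamma_1$ of $\Gamma'$, the set $\{f(\gamma)-\gamma v:\gamma\in\Gamma_1\}$ is unbounded.
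\end{enumerate}
\end{lemma}
\begin{proof}
Fix a copy of $V$ in $U$, and let $e_z=(z,1)\in\C^2$. We use the Eichler integral
$$
\Phi(z)=\re\int_i^z\frac{e_w^m}{(w+i)^{m+2}}\,dw\ \in V,
$$
and define $f(x)=x\,\Phi(x^{-1}i)$.

For $z=t+iy$, the matrix
$$
x_z=\begin{pmatrix}y^{-1/2}&-ty^{-1/2}\\0&y^{1/2}\end{pmatrix}
$$
sends $z$ to $i$, and $x_ze_z=y^{1/2}e_i$. So the real and imaginary parts of $e_z^m$ have $|\cdot|_z$-norm at most $Cy^{m/2}$. The derivative of $\Phi$ at $z$, measured with the hyperbolic metric and with $|\cdot|_z$, is therefore at most
$$
C\left(\frac{y}{|z+i|^2}\right)^{1+m/2}.
$$
This tends to $0$ as $z$ leaves the compact subsets of $\Hy$. Now
$$
f(gx)-gf(x)=gx\big(\Phi(x^{-1}g^{-1}i)-\Phi(x^{-1}i)\big),
$$
and the distance between the two points where $\Phi$ is evaluated does not depend on $x$. Integrating along the geodesic between them gives (1).

Suppose that (2) fails. Then $|\Phi(z)-v|_z$ is bounded on the orbit $\Gamma_1i$, and by density on all of $\Hy$. Applying a $G_1$-equivariant projection from $U$ to $V$, we may assume that $v\in V$.

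For $t\in\R$, let $\lambda_t$ be the functional on $V$ given by $\lambda_t(e^m)=\det(e,e_t)^m$. Since $x_ze_t=(0,y^{1/2})$ for $z=t+iy$, we have $|\lambda_t(v')|\leq Cy^{m/2}|v'|_z$ for every $v'\in V$. Take $v'=\Phi(z)-v$ and let $y\to0$. This gives
$$
\re\int_i^t\frac{(w-t)^m}{(w+i)^{m+2}}\,dw=\lambda_t(v)\qquad\mbox{for all }t\in\R .
$$
The right side is a polynomial in $t$ of degree at most $m$. Differentiating $m+1$ times, we find that $\re\,(t+i)^{-m-2}$ vanishes identically, which is false.
\end{proof}

Let $S_1$ be the unit sphere of $\End(U)$, regarded as the space of rays, with $\Gamma'$ acting by left multiplication. The rays through invertible matrices form an open subset of $S_1$. It is identified with the Lie group $\{|\det|=1\}$, in which $P$ is a closed subgroup. Hence there is a small open disc $\Sigma$ through $1$ such that $(x,\sigma)\mapsto x\sigma$ is a homeomorphism from $P\times\Sigma$ onto an open subset of $S_1$.

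Choose a continuous function $\theta$ with compact support in $\Sigma$ and $\theta(1)=1$. Define
$$
c_0(\gamma,x\sigma)=\theta(\sigma)\big(f(\gamma x)-\gamma f(x)\big),
$$
and put $c_0(\gamma,\cdot)=0$ outside $P\Sigma$. By Lemma \ref{pseudo}(1), the set where $|c_0(\gamma,\cdot)|\geq\epsilon$ is a compact subset of $P\Sigma$ for every $\epsilon>0$. So $c_0(\gamma,\cdot)$ is continuous on $S_1$. Moreover,
\begin{equation}
\label{coc}
c_0(\gamma\eta,\xi)=c_0(\gamma,\eta\xi)+\gamma c_0(\eta,\xi),\qquad c_0(\gamma,1)=f(\gamma).
\end{equation}

\subsection{Counterexample.}
We now prove Theorem \ref{counter}. Start with the linear action $\rho^{\oplus n}$ on $\T^{nd}$. As a representation,
$$
\R^{nd}=U^n\oplus(U')^n=\End(U)\oplus(U')^n .
$$
Let $S$ be the sphere of rays of $\R^{nd}$, and $S_2$ the unit sphere of $(U')^n$. Denote by $(t,\xi,\zeta)$ the ray through $(e^t\xi,\zeta)$, where $\xi\in S_1$, $\zeta\in S_2$ and $t\in[-\infty,+\infty]$. The coordinate $\xi$ is irrelevant when $t=-\infty$, and $\zeta$ is irrelevant when $t=+\infty$. For $0\leq s\leq1$ put
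$$
\alpha_s(\gamma)(t,\xi,\zeta)=\left(t+s\log\frac{|\gamma\xi|}{|\gamma\zeta|},\ \frac{\gamma\xi}{|\gamma\xi|},\ \frac{\gamma\zeta}{|\gamma\zeta|}\right).
$$
The logarithmic term is a cocycle, and it is bounded for each $\gamma$. So each $\alpha_s$ is an action by homeomorphisms of $S$, jointly continuous in $s$ and the point. The action $\alpha_1$ is the one induced by $\rho^{\oplus n}$, while $\alpha_0$ preserves $t$.

Replace the origin of $\T^{nd}$ by the sphere $S$. The linear action extends to this manifold with boundary, and equals $\alpha_1$ on the boundary. Attach a unit ball along $S$. On the sphere of radius $r$ of this ball let $\Gamma'$ act by $\alpha_{s(r)}$, where $s(r)=\max(0,2r-1)$. Let it fix the center $x_*$.

We obtain a continuous action on a manifold $X$ homeomorphic to $\T^{nd}$. The map $X\to\T^{nd}$ collapsing the ball is equivariant, and is homotopic to a homeomorphism. So the linear part of the action is $\rho^{\oplus n}$.

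In the region of the ball where $0<r<1/2$ and $t$ is finite, the coordinates $r$ and $t$ are invariant and $\xi$ is equivariant. Choose a continuous function $\beta$ with compact support in $(0,1/2)\times\R$ and $\beta(1/4,0)=1$. Define $c:\Gamma'\times X\to U\subset\R^d$ by
$$
c(\gamma,x)=\beta(r,t)\,c_0(\gamma,\xi)
$$
in this region, and by $c=0$ elsewhere. It is continuous, and by \eqref{coc} it is a cocycle. Therefore
$$
\alpha(\gamma)(x,y)=\big(\gamma x,\ \rho(\gamma)y+c(\gamma,x)\big)
$$
is an action by homeomorphisms of $X\times\T^d\cong\T^{(n+1)d}$. It fixes $(x_*,0)$. Since $c$ takes values in $\R^d$, its linear part is $\rho^{\oplus(n+1)}$.

Suppose that $h$ semiconjugates the restriction of $\alpha$ to a finite index subgroup $\Gamma_1$ with an affine action. That action has linear part $\rho^{\oplus(n+1)}$. The last $\T^d$-coordinate of $h$ has the form $y+\varphi(x,y)$, with $\varphi:X\times\T^d\to\R^d$ continuous. The equation of semiconjugacy says that, for each $\gamma\in\Gamma_1$,
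$$
c(\gamma,x)+\varphi\big(\alpha(\gamma)(x,y)\big)-\rho(\gamma)\varphi(x,y)
$$
is constant modulo $\Z^d$. By connectedness it is constant. Subtracting a constant from $\varphi$, we may assume that $\varphi(x_*,0)=0$. Evaluating at $(x_*,0)$ then shows that the expression above is zero.

Take $x_0\in X$ with $r=1/4$, $t=0$ and $\xi=1$. By \eqref{coc}, $c(\gamma,x_0)=f(\gamma)$, so
$$
f(\gamma)-\rho(\gamma)\varphi(x_0,0)=-\varphi\big(\alpha(\gamma)(x_0,0)\big).
$$
The right side is bounded, because the torus is compact. Projecting to $U$ along $U'$ contradicts Lemma \ref{pseudo}(2). This proves Theorem \ref{counter}.\qed

\begin{clly}
\label{hilbert}
The group $\SL(2,\Z[\sqrt2])$ has an action by homeomorphisms of $\T^{12}$ that lifts, whose linear part contains a hyperbolic element, and that is not virtually semiconjugate to any affine action.
\end{clly}
\begin{proof}
Let $\rho$ be the action on $\Z[\sqrt2]^2\cong\Z^4$. The two real embeddings of $\Z[\sqrt2]$ split $\R^4$ as the sum of the standard representations of the two factors. So we may take $\Gamma'=\Gamma$, $K$ trivial, $d=4$ and $n=2$. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ is hyperbolic on both summands. The action of Theorem \ref{counter} lifts because it has a global fixed point.
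\end{proof}

\begin{clly}
\label{iff}
Let $G=\SL(2,\R)^l$ with $l\geq2$, and let $\rho:\Gamma\to\GL(d,\Z)$ have no trivial constituent. The following conditions are equivalent:
\begin{enumerate}
\item For every $k\geq1$, every action of a finite index subgroup of $\Gamma$ on $\T^{kd}$ with linear part $\rho^{\oplus k}$ is virtually semiconjugate to its linear part.
\item Every constituent of $\rho$ is nontrivial on at least two factors.
\end{enumerate}
\end{clly}
\begin{proof}
Theorem \ref{semi} shows that (2) implies (1). If (2) fails, Theorem \ref{counter} shows that (1) fails.
\end{proof}

\section{Some final comments and questions.}

Question (3) of the introduction is not answered in full. We have not decided it for thin constituents on rank one factors other than $\SL(2,\R)$. Proposition \ref{main}(b) reduces the relevant cocycles to continuous cocycles of a proper quotient of $G$. We also say nothing about linear parts with a trivial constituent.

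The action of Corollary \ref{hilbert} uses three copies of the standard linear part: two to build the base $X$, and one to carry the cocycle. Is there an example on $\T^4$, with a single copy?

Finally, the construction gives homeomorphisms only. It seems plausible that flattening the actions along the exceptional spheres would give a smooth example, but we have not proved this.

\end{document}
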